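\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\U}{\mathcal U}
\newcommand{\E}{\mathcal E}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[The H\"older threshold for Lyapunov exponents]{The H\"older threshold for continuity of Lyapunov exponents in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a Zariski dense random product of $d\times d$ matrices as a cocycle over a two-sided Bernoulli shift. Call a gap between consecutive Lyapunov exponents stable if it is robustly present on all periodic orbits. We prove that the Lyapunov spectrum is continuous in the $\alpha$-H\"older topology if every unstable gap is smaller than $\alpha$, and discontinuous if some unstable gap is larger than $\alpha$. The threshold is thus a single consecutive gap, and not the width of the spectrum that appears in fiber bunching. The discontinuity statement holds for all little H\"older cocycles and gives a H\"older version of the Bochi--Viana dichotomy, with a sharp constant.
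\end{abstract}
\maketitle

\section{Introduction}

Lyapunov exponents respond very differently to continuous and to H\"older perturbations. In the uniform topology the picture is complete. By theorems of Bochi \cite{Boc} and Bochi--Viana \cite{BoV}, a gap between consecutive exponents survives small perturbations only if it comes from a dominated splitting, and so every gap of a generic cocycle is dominated. In the H\"older topology, Backes, Brown and Butler \cite{BBB} proved continuity for fiber bunched $2\times2$ cocycles, while Bocker-Neto and Viana \cite{BV} and Butler \cite{Bu1} found diagonal cocycles at which continuity fails.

Butler \cite{Bu1} asked what a generic cocycle looks like when fiber bunching is dropped. His examples become discontinuous as soon as bunching fails along typical orbits, and he later asked whether this is a general rule \cite[Problem 4.10]{V20}. In this paper we locate the threshold in every dimension. For $d\ge3$ it turns out not to be a bunching condition at all.

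Let $\Sigma=\{0,\dots,q-1\}^{\Z}$ with $q\ge 2$, let $f$ be the left shift, and let $\mu$ be a fully supported Bernoulli measure. We use the metric
\[
\dist(x,y)=e^{-N(x,y)},\qquad N(x,y)=\min\{|n|:x_n\ne y_n\}.
\]
(For the metric $2^{-N}$ of \cite{Bu1}, compare the gaps below with $\alpha\log2$ instead of $\alpha$.) For $\alpha>0$ let $C^\alpha$ be the space of $\alpha$-H\"older maps $A:\Sigma\to GL(d,\R)$, with the topology of the norm
\[
\|A\|_\alpha=\sup_x\|A(x)\|+\sup_{x\ne y}\frac{\|A(x)-A(y)\|}{\dist(x,y)^\alpha}.
\]
The \emph{little H\"older space} $c^\alpha\subset C^\alpha$ is the closure of the set of locally constant cocycles. It contains $C^{\alpha'}$ for all $\alpha'>\alpha$. Write $A^n(x)=A(f^{n-1}x)\cdots A(x)$, let $\la_1\ge\dots\ge\la_d$ be the Lyapunov exponents of $A$ with respect to $\mu$, and put
\[
\La_i(A)=\la_1+\dots+\la_i=\inf_n\frac1n\int\log\|\wedge^iA^n\|\,d\mu,\qquad g_i(A)=\la_i-\la_{i+1}.
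\]
Each $\La_i$ is upper semicontinuous.

A matrix has an \emph{$i$-gap} if its eigenvalues, listed by decreasing modulus, satisfy $|\mu_i|>|\mu_{i+1}|$. We call $A$ \emph{$i$-stable} if $B^n(x)$ has an $i$-gap for every $B$ in some $C^\alpha$ neighborhood of $A$ and every periodic point $x=f^nx$. This is the analogue for cocycles of the star property in the theory of structural stability \cite{Ma}. We call $A$ \emph{$i$-dominated} if the singular values of $A^n(x)$ satisfy $\sigma_{i+1}/\sigma_i\le Ce^{-cn}$ uniformly in $x$. This is equivalent to the existence of a dominated splitting of index $i$ \cite{BG}. It is an open condition, and it implies $i$-stability.

Our main theorem concerns products of independent random matrices.

\begin{thm}\label{main}
Let $A(x)=A_{x_0}$, where $A_0,\dots,A_{q-1}\in GL(d,\R)$ generate a group whose Zariski closure contains $SL(d,\R)$.
\begin{enumerate}
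\item[(a)] If for each $1\le i<d$ either $A$ is $i$-stable or $g_i(A)<\alpha$, then all Lyapunov exponents are continuous on a neighborhood of $A$ in $C^\alpha$.
\item[(b)] If for some $i$ the cocycle $A$ is not $i$-stable and $g_i(A)>\alpha$, then $\La_i$ is discontinuous at $A$ in $C^\alpha$.
\end{enumerate}
\end{thm}

\begin{cor}
Suppose in addition that some product of the matrices $A_0,\dots,A_{q-1}$ has all its eigenvalues of the same modulus, as happens for every symmetric random walk. Put
\[
\alpha_*=\max_{1\le i<d}(\la_i-\la_{i+1}).
\]
Then the Lyapunov spectrum is continuous at $A$ in $C^\alpha$ for $\alpha>\alpha_*$, and discontinuous for $\alpha<\alpha_*$.
\end{cor}

Fiber bunching, even in its nonuniform form, requires $\alpha>\la_1-\la_d$. All gaps of $A$ are positive \cite{GM}, so for $d\ge3$ we have $\alpha_*<\la_1-\la_d$. Part (a) therefore gives continuity in a range where the usual construction of holonomies is unavailable, even almost everywhere.

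Above the threshold we need no assumption on the form of the cocycle, and we can identify the continuity points exactly.

\begin{thm}\label{above}
If $A\in C^\alpha$ is $i$-stable, then $\La_i$ is continuous on a neighborhood of $A$ in $C^\alpha$. If $A\in c^\alpha$ is not $i$-stable and $g_i(A)>\alpha$, then the restriction of $\La_i$ to $c^\alpha$ is discontinuous at $A$.
\end{thm}

This contains Theorem \ref{main}(b), and it leads to an answer to the question about generic behavior. The second half of the next statement allows the alphabet to be a Cantor set $X$, with any metric of diameter at most $1$ and any fully supported probability measure. In that case $X^\Z$ carries the product measure and the metric $\max_ne^{-|n|}\dist(x_n,y_n)$, and $c^\alpha$ is defined as before.

\begin{thm}\label{generic}
For every $A$ in a residual subset of $c^\alpha$ and every $i$, either $A$ is $i$-stable or $\la_i-\la_{i+1}\le\alpha$. If the alphabet is a Cantor set, then for every $A$ in a residual subset of $c^\alpha$ and every $i$, either $A$ is $i$-dominated or $\la_i-\la_{i+1}\le\alpha$.
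\end{thm}

Formally setting $\alpha=0$ gives back the Bochi--Viana dichotomy. The bound in the first statement cannot be replaced by $(1-\e)\alpha$. Indeed, take $A$ as in Theorem \ref{main} such that for each $i$ some product has a non-real conjugate pair in positions $i,i+1$, and take $\alpha$ slightly larger than $\alpha_*$. No cocycle near $A$ is $i$-stable for any $i$, and by part (a) all these cocycles have a gap close to $\alpha$. All the results hold for $SL(d,\R)$ as well, since dividing by $|\det|^{1/d}$ changes neither the gaps nor stability.

For $SL(2,\R)$, Theorem \ref{main}(a) is due to Freijo and Marin \cite[Theorem B]{FM}, who use nonuniform holonomies. If the perturbations also depend only on $x_0$, continuity always holds \cite{BV,AEV}. The discontinuity examples of \cite{BV,Bu1,MS} are all diagonal. Those of \cite{BV} can have arbitrarily small exponents, so (a) does need some irreducibility. For Butler's cocycles, the inequality $g_1>\alpha$ of Theorem \ref{above} is the strict form of his condition $\sigma^{4p-2}\ge2^\alpha$.

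Part (b) contradicts Theorem 1.1 of the preprint \cite{Bu2}, which asserts that irreducible random products in $SL(2,\R)$ are continuity points for every $\alpha>0$. The example given there is generated by $\mathrm{diag}(2,\frac12)$ and the rotation by $\pi/4$. Two rotations carry the expanding axis of the first matrix to its contracting axis, and the perturbation of Section \ref{swap} then applies directly for all $\alpha<2\la_1$.

The proof of discontinuity uses the exchange of Oseledets directions that goes back to Ma\~n\'e and Bochi and appears in \cite{BV,Bu1}. We combine it with the H\"older continuity of Oseledets spaces on large sets (compare \cite{ABF}): when $g_i>\alpha$, these spaces are regular enough to be matched exactly by an $\alpha$-H\"older perturbation.

The main new argument is the proof of Theorem \ref{main}(a). An exponent can drop only if the flag produced by the past is very often in special position relative to the flag determined by the future. Any special position, however degenerate, involves two \emph{adjacent} indices $j,j+1$. It can be recorded by a vector in $\wedge^j\R^d$ whose growth falls short of the top rate by only $g_j$. If $g_j<\alpha$, such a vector is almost determined by the past, although the full flag need not be, and fresh randomness expels it from its special position. This gives an estimate of Wegner type, which we propagate by a multiscale induction in the style of \cite{vDK}.

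Two questions are left open.

\textbf{Question 1}: What happens in Theorem \ref{main} when the largest unstable gap equals $\alpha$? When some unstable gap exceeds $\alpha$, which individual exponents remain continuous?

\textbf{Question 2}: Over a finite alphabet, can ``$i$-stable'' be replaced by ``$i$-dominated'' in Theorem \ref{generic}? The two notions agree for random products in $SL(2,\R)$, by an argument of Avila \cite{Yo}. In general the question is close to Gourmelon's ellipticity/domination conjecture \cite[Conjecture 2.3]{Go}, and we make no claim about it.

\section{Selection of Parameters, Definitions}

Throughout, $A$ is fixed and $B$ ranges over a small neighborhood of $A$ in $C^\alpha$. The letters $C,c$ denote positive constants that may change from line to line. For integers $s\le t$ put
\[
B_{s,t}(x)=B^{t-s}(f^sx),\qquad \phi_k(s,t)=\log\|\wedge^kB_{s,t}(x)\|,
\]
with $\phi_0=0$. For $r\le s\le t$ the \emph{cancellation} at time $s$ is
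\[
D_k(r,s,t)=\phi_k(r,s)+\phi_k(s,t)-\phi_k(r,t).
\]
We fix three parameters.
\begin{itemize}
\item $\bar p<1$ is the largest probability of a single symbol.
\item $\Gamma\ge1$ is an integer such that $\|\wedge^kB(x)^{\pm1}\|\le e^\Gamma$ for all $B$, $x$ and $k$. Then
\begin{equation}\label{trivial}
0\le D_k(r,s,t)\le2\Gamma\min(s-r,t-s).
\end{equation}
\item $K\ge 1$ is an integer with the following \emph{locality} property. If $I$ is an interval of length at most $n$ and $x,y$ agree at all coordinates within distance $Kn$ of $I$, then $\phi_k(s,t)$ differs by at most $1$ at $x$ and $y$ for all $s\le t$ in $I$. Any large $K$ works, since the two products differ by at most $Cne^{(\Gamma-\alpha K)n}$ and have norm at least $e^{-\Gamma n}$.
\end{itemize}

Both continuity statements will come from the following criterion.

\begin{lem}\label{criterion}
If $\int D_k(0,n,2n)\,d\mu\le C\sqrt n$ for all large $n$, uniformly for $B$ in an open set $\U$, then $\La_k$ is continuous on $\U$.
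\end{lem}

\begin{proof}
The functions $F_n(B)=\frac1n\int\phi_k(0,n)\,d\mu$ are continuous, and $0\le F_n-F_{2n}\le Cn^{-1/2}$. So $F_{2^l}$ converges uniformly to $\La_k$.
\end{proof}

For an invertible operator $G$ on a Euclidean space, choose unit vectors $u(G),v(G)$ with $Gv(G)=\|G\|u(G)$, and put $\kappa(G)=\sigma_2(G)/\sigma_1(G)$. When $G=\wedge^kM$, we have $\kappa(G)=\sigma_{k+1}(M)/\sigma_k(M)$, and we take for $u(G)$ and $v(G)$ the wedges of the first $k$ left and right singular vectors of $M$. The singular value decomposition gives the standard inequalities (see \cite{DK})
\begin{equation}\label{angle}
|\ip{v(Q)}{u(P)}|\le\frac{\|QP\|}{\|Q\|\,\|P\|}\le|\ip{v(Q)}{u(P)}|+\kappa(P)+\kappa(Q),
\end{equation}
\begin{equation}\label{step}
\sin\angle(v(MG),v(G)),\ \ \sin\angle(u(GM),u(G))\le\|M\|\,\|M^{-1}\|\,\kappa(G).
\end{equation}
We measure distances between subspaces by their Pl\"ucker lines or, equivalently up to constants, by their orthogonal projections $P_E$. The representation $\wedge^i$ is absolutely irreducible, so by Burnside's theorem
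\begin{equation}\label{span}
\text{$\{\wedge^iR:R\in\mathcal O\}$ spans $\mathrm{End}(\wedge^i\R^d)$ for every nonempty open set $\mathcal O$.}
\end{equation}

Finally, a \emph{truncation} $\varpi_k:\Sigma\to\Sigma$ is a map that sends each cylinder $[x_{-k}\dots x_k]$ to one point of that cylinder. Truncations are $1$-Lipschitz, so $\|\psi\circ\varpi_k\|_\alpha\le\|\psi\|_\alpha$ for all $\psi$. Consequently $A\circ\varpi_k\to A$ in $C^\alpha$ when $A\in c^\alpha$, uniformly in the choice of $\varpi_k$.

\section{Construction}\label{construction}

In this section and the next we prove the following.

\begin{prop}\label{drop}
Let $A\in c^\alpha$ fail to be $i$-stable, and let $\U$ be an open neighborhood of $A$ in $c^\alpha$ on which $g_i>\alpha$. Then $\U$ contains locally constant cocycles $B$ and $L$ with $\La_i(L)<\La_i(B)-\alpha/100$.
\end{prop}

This implies the second statement of Theorem \ref{above}. Indeed, if $\La_i|_{c^\alpha}$ were continuous at $A$, then $g_i=2\La_i-\La_{i-1}-\La_{i+1}$ would be lower semicontinuous there, and the proposition would apply to arbitrarily small $\U$.

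\subsection{Creating a tangency}

\begin{lem}\label{linear}
Suppose that $W\in GL(d,\R)$ has no $i$-gap. Let $\mathcal N$ be a neighborhood of $W$, and let $\mathcal G$ and $\mathcal G'$ be nonempty open sets of subspaces of dimensions $i$ and $d-i$. Then for infinitely many $n$ there are $W_n\in\mathcal N$, $E\in\mathcal G$ and $F\in\mathcal G'$ with $W_n^nE\cap F\ne0$.
\end{lem}

\begin{proof}
After rescaling, $|\mu_i|=|\mu_{i+1}|=1$. Using the real Schur form, we move the eigenvalues slightly so that they become distinct, keeping those of modulus $1$ on the unit circle. (Two equal real eigenvalues can be turned into a conjugate pair.) Write $\R^d=V_+\oplus V_0\oplus V_-$ according to whether the eigenvalues have modulus larger than, equal to, or smaller than $1$. Then $\dim V_+<i$ and $\dim V_-<d-i$. The space $V_0$ is a sum of planes on which $W$ is conjugate to a rotation, and of at most two lines, with eigenvalues $1$ and $-1$.

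Choose $E\in\mathcal G$ that projects onto $V_+$ and contains a vector $e_0+e_-\in V_0\oplus V_-$, and choose $F\in\mathcal G'$ that contains a vector $e'_++e'_0\in V_+\oplus V_0$. By the dimension count and a small perturbation, we can arrange that $e_0$ and $e_0'$ have nonzero components in every summand of $V_0$. There are then $\iota\in\{0,1\}$ and a matrix $S$, commuting with $W$ and vanishing on $V_\pm$, such that $W^\iota e^Se_0=\pm e_0'$.

Let $n\to\infty$ along a sequence for which $W^n|_{V_0}\to W^\iota|_{V_0}$, and put $W_n=We^{S/n}$. Then $W_n^n(e_0+e_-)\to\pm e_0'$. Moreover every vector of $V_+$ is a limit of vectors of $W_n^nE$. Hence so is $e'_++e'_0$, and for large $n$ the space $W_n^nE$ meets a subspace close to $F$.
\end{proof}

For a word $a$, let $\bar a$ be the periodic point $\dots aa.aa\dots$, where the dot precedes coordinate $0$. Given $a$ and another word $h$, let $y_h=\dots aa.haa\dots$. For a locally constant cocycle $B$ put
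\[
M=B^{|a|}(\bar a),\qquad H(h)=M^{-n}B_{-n|a|,\,|h|+n|a|}(y_h)\,M^{-n},
\]
which does not depend on $n$ once $n$ is large. If $M$ has an $i$-gap, let $E_a\oplus F_a$ be the corresponding invariant splitting, with $\dim E_a=i$.

\begin{lem}\label{tangency}
There are a locally constant $B\in\U$ and words $a,h,h_1,\dots,h_J$ such that:
\begin{enumerate}
\item $B(x)$ depends only on the $x_n$ with $|n|\le|a|$, and each of $h,h_1,\dots,h_J$ begins and ends with $a$;
\item the eigenvalues of $M$ satisfy $|\mu_i/\mu_{i+1}|>e^{\alpha|a|}$;
\item $y_h$ is not periodic, and $H(h)E_a\cap F_a\ne0$;
\item the operators $\wedge^iH(h_l)$ span $\mathrm{End}(\wedge^i\R^d)$.
\end{enumerate}
\end{lem}

\begin{proof}
By Kalinin's theorem \cite[Theorem 1.4]{Ka}, the exponents of a H\"older cocycle with respect to $\mu$ are limits of its exponents at periodic points. So there is a primitive word $a$ for which (2) holds for $A$. We shrink $\U$ so that (2) holds throughout $\U$.

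Since $A$ is not $i$-stable, some cocycle very close to $A$ has no $i$-gap at some periodic point $\bar b$, with $b$ primitive. Compose this cocycle with a truncation $\varpi_k$, with $k$ large, that fixes the orbit of $\bar b$. We obtain a locally constant $B\in\U$ for which $W=B^{|b|}(\bar b)$ has no $i$-gap. By (2), the orbits of $\bar a$ and $\bar b$ are different.

The points $y^-=\dots aa.bb\dots$ and $y^+=\dots bb.aa\dots$ are isolated in the compact set formed by the orbits of $\bar a,\bar b,y^-,y^+$. Take small disjoint cylinders $Z^-,Z^0,Z^+$ around $y^-,\bar b,y^+$, which the orbit of $\bar a$ avoids. For large $n$, the orbit of $y_{b^n}$ visits $Z^-$ only at time $0$ and $Z^+$ only at time $n|b|$. It visits $Z^0$ exactly at the times $l|b|$ with $l_0\le l\le n-l_1$, where $l_0,l_1\ge1$ do not depend on $n$.

Multiply $B$ on the right by constant matrices $R^-,R^0,R^+$, close to the identity, on these three cylinders. This leaves $M$ unchanged and gives
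\[
H(b^n)=P_4R^+P_3\,(WR^0)^{n-l_0-l_1+1}\,P_2R^-P_1,
\]
with invertible matrices $P_1,\dots,P_4$ independent of $n$, $R^\pm$ and $R^0$. The subspaces $P_2R^-P_1E_a$ and $(P_4R^+P_3)^{-1}F_a$ range over open sets. Lemma \ref{linear} therefore yields (3) with $h=b^n$.

Next take $J=\binom di^2$ words $h_l$ such that the points $y_{h_l}$ lie on distinct nonperiodic orbits, all different from that of $y_h$. Perturbing $B$ on small cylinders around these points moves the matrices $H(h_l)$ independently through open sets, and changes neither $M$ nor $H(h)$. By \eqref{span} we can achieve (4).

Finally, replace $a$ by a high power, and then each word $h'$ among $h,h_1,\dots,h_J$ by $ah'a$. This gives (1) and preserves the other properties.
\end{proof}

By (1), the product of $B$ along any occurrence of $h$ flanked by $a$ on both sides is $H(h)$. The same is true for the $h_l$, and the corresponding product along $a^m$ is $M^m$.

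\subsection{Matching the Oseledets spaces}\label{swap}

Fix $B$ as in Lemma \ref{tangency}. In the rest of this section and in Section \ref{analysis}, constants may depend on $B$ but not on the large integer $m$ introduced below.

Let $E(x)\oplus F(x)$ be the Oseledets splitting of $B$ into the fastest $i$ and the slowest $d-i$ directions. Since $g_i(B)>\alpha$, for almost every $x$ there is $\Theta<\infty$ such that
\begin{equation}\label{pesin}
\kappa(\wedge^iB_{-n,0}(x))\le\Theta e^{-\alpha n},\qquad\kappa(\wedge^iB_{0,n}(x))\le\Theta e^{-\alpha n}\qquad(n\ge0).
\end{equation}
By \eqref{step} and the Oseledets theorem, the lines of $u(\wedge^iB_{-n,0})$ and $v(\wedge^iB_{0,n})$ are then within $C\Theta e^{-\alpha n}$ of the Pl\"ucker lines of $E(x)$ and $F(x)^\perp$. As $B$ is locally constant, it follows that $E$ is $\alpha$-H\"older on the set where the first inequality holds with a given $\Theta$. The same holds for $F$ and the second inequality.

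On the cylinder $[a.a]$, the space $E(x)$ depends only on the past $(x_n)_{n<0}$, and $F(x)$ only on the future $(x_n)_{n\ge0}$. Consider the smallest subspace of $\wedge^i\R^d$ that contains the Pl\"ucker line of $E(x)$ for almost every $x\in[a.a]$. It is invariant under each $\wedge^iH(h_l)$, because any past can be continued by $h_la$. By (4) it is the whole space. Hence $E(x)$ is transverse to $F_a$ with positive probability on $[a.a]$. The same argument for the adjoint operators shows that $F(x)$ is transverse to $E_a$ with positive probability.

Fix a large $\Theta$. Let $\Omega^-$ be the set of pasts ending in $a$ for which, on $[a.a]$, the first inequality of \eqref{pesin} holds and $\angle(E,F_a)\ge1/\Theta$. Define a set $\Omega^+$ of futures beginning with $a$ in the same way, using the second inequality and $\angle(F,E_a)$. Both sets have positive measure. By the Lebesgue density theorem there are words $a^-$ ending in $a$ and $a^+$ beginning with $a$ such that $\Omega^-$ fills at least $9/10$ of the pasts ending in $a^-$, and $\Omega^+$ fills at least $9/10$ of the futures beginning with $a^+$. For large $m$ put
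\[
Z=[a^-a^m.\,h\,a^ma^+].
\]
For $x\in Z$ write $x'=f^{-m|a|}x$ and $x''=f^{|h|+m|a|}x$. Let $Y$ be the set of $x\in Z$ such that the past of $x'$ is in $\Omega^-$ and the future of $x''$ is in $\Omega^+$. Then $\mu(Y)\ge0.81\,\mu(Z)$, and on $Y$
\[
E(x)=M^mE(x'),\qquad F(x)=H(h)^{-1}M^{-m}F(x'').
\]

By (2) there is $\alpha_1>\alpha$ such that $M^m$ contracts the set of $i$-planes making angle at least $1/\Theta$ with $F_a$ toward $E_a$, with Lipschitz constant $Ce^{-\alpha_1m|a|}$. The same holds for $M^{-m}$, with the roles of $E_a$ and $F_a$ exchanged. The maps $x\mapsto x'$ and $x\mapsto x''$ have Lipschitz constant $Ce^{m|a|}$. Hence on $Y$ the functions $E$ and $F$ are within $Ce^{-\alpha_1m|a|}$ of $E_a$ and $H(h)^{-1}F_a$ respectively, and their H\"older constants are at most $Ce^{-(\alpha_1-\alpha)m|a|}$.

By (3) there is a unit vector $e\in E_a\cap H(h)^{-1}F_a$. For $x\in Y$ put
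\[
R(x)=I+\frac{(P_{F(x)}e-P_{E(x)}e)\,(P_{E(x)}e)^*}{|P_{E(x)}e|^2}.
\]
This matrix sends $P_{E(x)}e$ to $P_{F(x)}e$, so
\begin{equation}\label{matched}
R(x)E(x)\cap F(x)\ne0\qquad(x\in Y).
\end{equation}
On $Y$, the function $R-I$ is bounded by $Ce^{-\alpha_1m|a|}$ and has H\"older constant at most $Ce^{-(\alpha_1-\alpha)m|a|}$. Extend its entries to $Z$ with the same bounds, by McShane's extension theorem, and put $R=I$ outside $Z$. The distance from $Z$ to its complement is at least $ce^{-m|a|}$. Therefore $\|R-I\|_\alpha\to0$ as $m\to\infty$. We define $L=BR$.

\section{Analysis of the Lyapunov exponents of $L$}\label{analysis}

Let $n=\lfloor1/(4\mu(Z))\rfloor$, which grows exponentially with $m$. Choose $n_0$, independent of $m$, such that the function $\psi=n_0^{-1}\log\|\wedge^iB^{n_0}\|$ has integral less than $\La_i(B)+\alpha/1000$. Cutting $[s,t]$ into blocks of length $n_0$ in each of the $n_0$ possible ways and averaging, we get
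\[
\log\|\wedge^iB_{s,t}(x)\|\le C+\sum_{s\le l<t}\psi(f^lx).
\]
Let $\nu(x)$ be the number of times $0\le l<n$ with $f^lx\in Z$, so that $\int\nu\,d\mu\le1/4$. Cutting at these times gives, for every $x$,
\begin{equation}\label{all}
\log\|\wedge^iL^n(x)\|\le C(\nu(x)+1)+\sum_{0\le l<n}\psi(f^lx).
\end{equation}

Let $G$ be the set of $x$ for which $\nu(x)=1$, the time $t$ of the visit lies in $[n/4,3n/4]$, and $f^tx\in Y$. For $x\in G$ we have $L^n(x)=B_{t,n}(x)R(f^tx)B_{0,t}(x)$. Points of $Y$ satisfy \eqref{pesin} with $\Theta$ replaced by $e^{Cm}$. So, up to errors of size $e^{Cm-\alpha n/4}$, the normalized operators $\wedge^iB_{0,t}$ and $\wedge^iB_{t,n}$ have rank one. The image of the first is the Pl\"ucker line of $E(f^tx)$, and the kernel of the second is orthogonal to the Pl\"ucker line of $F(f^tx)^\perp$. By \eqref{matched}, the product of the main terms vanishes. Thus
\begin{equation}\label{good}
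\log\|\wedge^iL^n(x)\|\le Cm-\frac{\alpha n}4+\sum_{0\le l<n}\psi(f^lx)\qquad(x\in G).
\end{equation}

It remains to estimate $\mu(G)$. Given a visit to $Z$, the probability of another visit $l$ steps earlier or later equals $\mu(Z)$ if $l$ is at least the length of the word defining $Z$, and is at most $\bar p^{\,l}$ otherwise. For each fixed $l\ge 1$ it vanishes when $m$ is large, because $Z$ shrinks to the nonperiodic point $y_h$. Hence, for large $m$,
\[
\mu(G)\ge\Bigl(\frac n2-1\Bigr)\mu(Z)\bigl(0.81-n\mu(Z)-o(1)\bigr)\ge\frac1{16}.
\]
Integrating \eqref{all} and \eqref{good}, we obtain for large $m$
\[
\frac1n\int\log\|\wedge^iL^n\|\,d\mu\le\La_i(B)+\frac\alpha{1000}-\frac\alpha{64}+o(1)<\La_i(B)-\frac\alpha{100}.
\]
This strict inequality persists if we replace $R$ by $R\circ\varpi_k$ with $k$ large, and doing so does not increase $\|R-I\|_\alpha$. Then $L$ is locally constant and lies in $\U$, and $\La_i(L)$ is at most the left side above. This proves Proposition \ref{drop}.

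\section{Analysis near a stable cocycle}

The next estimate and Lemma \ref{criterion} give the first statement of Theorem \ref{above}, since the estimate implies $\int D_i(0,n,2n)\,d\mu\le C\log(2n)$.

\begin{prop}\label{stable}
Let $A\in C^\alpha$ be $i$-stable. For all $B$ near $A$, all $r<s<t$ and all $w\ge0$,
\[
\mu\{D_i(r,s,t)>w\}\le C(t-r)e^{-cw}.
\]
\end{prop}

\begin{proof}
Put $n=t-r$. We show that for each integer $m\ge1$ we have $D_i(r,s,t)\le Cm$ outside a set of measure $Cn\bar p^{\,m}$. By \eqref{trivial} we may assume $m\le n$.

Let $y$ agree with $x$ on $[r-Kn,t+Kn]$ and equal $0$ elsewhere. By locality it suffices to bound $D_i(r,s,t)$ at $y$. For $l\in\{r,s,t\}$ consider the word $y_{l-m}\dots y_{l+m}$. The probability that it also occurs at a given position $l'\ne l$ is at most $\bar p^{\,2m+1}$. To see this, reveal its letters one at a time, from left to right if $l'<l$ and from right to left otherwise. Only $Cn$ positions $l'$ give different conditions. So, outside a set of measure $Cn\bar p^{\,m}$, each of the three words occurs exactly once in $y$.

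Fix such a $y$. Multiply $B$ on the right by $I+T_r$, $I+T_s$ and $I+T_t$ on the three cylinders defined by these words. Let $\mathcal Q$ be the cube of triples $T=(T_r,T_s,T_t)$ all of whose entries are at most $\tau=ce^{-\alpha m}$ in absolute value. If $c$ is small, the perturbed cocycle has $i$-gaps at all periodic points for every $T\in\mathcal Q$.

Let $y^N$ be the point of period $2N+1$ that agrees with $y$ on $[-N,N]$. For large $N$, the perturbed product over one period, starting at time $r$, is
\[
W_N(I+T_t)Q_N(I+T_s)P_N(I+T_r).
\]
Here $P_N\to P=B_{r,s}(y)$, $Q_N\to Q=B_{s,t}(y)$, and $W_N$ does not depend on $T$. Apart from a bounded number at each end, the factors of $W_N$ are close to $B(\bar0)$, which has an $i$-gap. Hence $\kappa(\wedge^iW_N)\to0$. Along a subsequence, $\wedge^iW_N/\|\wedge^iW_N\|$ converges to $\xi\eta^*$, where $\xi$ and $\eta$ are decomposable unit vectors. Put
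\[
\Delta(T)=\bigl\langle\eta,\ \wedge^i\bigl((I+T_t)Q(I+T_s)P(I+T_r)\bigr)\xi\bigr\rangle.
\]

The $i$th exterior power of the periodic product has a simple real eigenvalue of largest modulus. This eigenvalue is nonzero and continuous in $T$, so its sign is constant on $\mathcal Q$. After division by $\|\wedge^iW_N\|$, it converges to $\Delta(T)$ whenever $\Delta(T)\ne0$. Therefore $\Delta$ does not take both signs on $\mathcal Q$.

The function $\Delta$ is affine in each of its $3d^2$ variables. So $\Delta(0)$ is the average of its values at the vertices of $\mathcal Q$, and $|\Delta(0)|\ge2^{-3d^2}\max_{\mathcal Q}|\Delta|$. Since $\Delta$ has degree at most $3d$, this maximum is at least $c\tau^{3d}$ times the maximum over the unit cube. By \eqref{span}, each $\wedge^i(I+T_l)$ can be replaced by an arbitrary operator of norm one, at the cost of a constant. Choosing rank one operators that align the singular vectors, we see that the maximum over the unit cube is at least $c\|\wedge^iQ\|\,\|\wedge^iP\|$. Altogether
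\[
\|\wedge^i(QP)\|\ge|\Delta(0)|\ge c\tau^{3d}\|\wedge^iQ\|\,\|\wedge^iP\|,
\]
which says that $D_i(r,s,t)\le Cm$.
\end{proof}

\section{Analysis near a random product}

We now prove Theorem \ref{main}(a). In this section $\La_k$ and $g_k$ denote the numbers attached to $A$. We use two classical consequences of Zariski density. First, all the $g_k$ are positive \cite{GM}. Second, Le Page's large deviation estimate holds in every exterior power (see \cite[Chapter V]{BL} or \cite[Chapter 14]{BQ}): for each $\e>0$ there are $C,c>0$ such that for all $k$, all $n$ and all unit vectors $\zeta\in\wedge^k\R^d$,
\begin{equation}\label{ldt}
\mu\bigl\{\,\bigl|\log|\wedge^kA^n\zeta|-n\La_k\bigr|>\e n\bigr\}\le Ce^{-cn}.
\end{equation}
The same estimate holds with $\|\wedge^kA^n\|$ in place of $|\wedge^kA^n\zeta|$.

\subsection{Regular intervals}

An integer interval $I$ is \emph{$(\delta,w)$-regular} for $B$ at $x$ if
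\[
|\phi_k(s,t)-(t-s)\La_k|\le\delta(t-s)+w\qquad\text{for all $s\le t$ in $I$ and all $1\le k\le d$.}
\]
Put $\gamma=\frac12\min_kg_k$. We always assume $\delta\le\frac18\min(\gamma,\alpha)$ and $w\ge1$.

\begin{lem}\label{regular}
Let $r\le s\le t$ lie in a $(\delta,w)$-regular interval, and let $1\le k<d$. With constants independent of $\delta$ and $w$:
\begin{enumerate}
\item $\kappa(\wedge^kB_{s,t})\le e^{4w-\gamma(t-s)}$;
\item $\angle(v(\wedge^kB_{r,s}),v(\wedge^kB_{r,t}))\le Ce^{4w-\gamma(s-r)}$ and $\angle(u(\wedge^kB_{s,t}),u(\wedge^kB_{r,t}))\le Ce^{4w-\gamma(t-s)}$, the angles being taken between lines;
\item $D_k(r,s,t)\le Cw$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from $\log\kappa=\phi_{k-1}+\phi_{k+1}-2\phi_k$, and (2) follows by summing \eqref{step}. For (3), let $l=\lceil C'w\rceil$ with $C'$ a large constant. If $\min(s-r,t-s)\le l$, use \eqref{trivial}. Otherwise, regularity gives $D_k(s-l,s,s+l)\le4\delta l+3w$. Applying \eqref{angle} twice, together with (1) and (2), we get
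\[
e^{-D_k(r,s,t)}\ge e^{-\gamma l/2-3w}-Ce^{4w-\gamma l}\ge e^{-Cw}.\qedhere
\]
\end{proof}

\subsection{Escape from a small gap}

The following lemma is the only place where the inequality $g_j<\alpha$ is used.

\begin{lem}\label{escape}
There are $\beta>0$, an integer $m$ and a neighborhood of $A$ with the following property. Let $B$ lie in this neighborhood, let $g_j<\alpha$, and let $T$ be a large multiple of $m$. Let $\E\subset\Sigma$ be a measurable set, and let $z,\eta:\E\to\wedge^j\R^d$ be maps with $|z|\le1$ and $|\eta|=1$. Suppose that for all $x,y\in\E$:
\begin{enumerate}
\item $|z(x)-z(y)|\le e^{\beta T-\alpha n}$ if $0\le n\le T$ and $x,y$ agree at all coordinates less than $n$;
\item $|\wedge^jB^T(x)\,z(x)|\ge e^{(\La_j-g_j-\beta)T}$;
\item $|(\wedge^jB^T(x)^*)^{-1}\eta(x)|\le e^{-(\La_j-\beta)T}$;
\item $|\ip{\eta(x)}{z(x)}|\le e^{-5\Gamma T}$.
\end{enumerate}
Then $\mu(\E)\le e^{-cT}$.
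\end{lem}

\begin{proof}
It suffices to treat one index $j$. Write $g=g_j$ and $\La=\La_j$. We choose parameters in the following order.
\begin{itemize}
\item $\alpha'=(\alpha+g)/2$ and $\theta=(\alpha'-g)/(2\alpha')$.
\item $\beta\le1$ satisfies $10\beta\le\alpha'-g$ and $96\beta\le\theta g$.
\item $m$ is so large that $\sigma:=e^{-gm/8}\le\frac12$ and that $\hat G=\wedge^jA^m$ has the following two properties. The mean of $1+\log\|\hat G\|$ is at most $(\La+\beta)m$. For each unit vector $\zeta$, with probability at least $1-4^{-2/\theta}$,
\begin{equation}\label{kick}
\kappa(\hat G)\le\sigma^4\quad\text{and}\quad|\hat G\zeta|\ge\sigma\|\hat G\|.
\end{equation}
This is possible by \eqref{ldt}.
\item $\tau>0$ is so small that the following holds. If $(\hat G,\zeta)$ satisfies \eqref{kick}, $\|G-\hat G\|\le\tau$, and $\bar z,\bar\eta$ are unit vectors with $|\bar z-\zeta|\le\tau$ and $|G^*\bar\eta|\ge\sigma\|\hat G\|$, then
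\begin{equation}\label{transverse}
|\ip{\bar\eta}{G\bar z}|\ge\tau.
\end{equation}
Such a $\tau$ exists by compactness, because for $G=\hat G$ and $\bar z=\zeta$ the left side is at least $((\sigma-\sigma^4)^2-\sigma^4)\|\hat G\|>0$.
\item The neighborhood is so small that $\e:=\|\wedge^jB^m-\wedge^jA^m\|_\alpha$ is much smaller than $\tau$ and $e^{-\Gamma m}$, as required below.
\end{itemize}

Write $T=Nm$. For $0\le l<N$ put
\[
G_l=\wedge^jB_{lm,(l+1)m},\qquad\hat G_l=\wedge^jA_{lm,(l+1)m},\qquad a_l=1+\log\|\hat G_l\|.
\]
The $\hat G_l$ are independent, and $\|G_l\|\le e^{a_l}$. By Hoeffding's inequality, after removing from $\E$ a set of measure $e^{-cT}$ we may assume $\sum a_l\le(\La+2\beta)T$. Define $z_0=z$, $z_{l+1}=G_lz_l$, $\eta_0=\eta$ and $\eta_{l+1}=(G_l^*)^{-1}\eta_l$. Bars will denote normalized vectors.

\emph{Many times are predictable.} As in the Pliss lemma, consider
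\[
S_l=\alpha'ml+\log|z_l|-(a_0+\dots+a_{l-1}).
\]
We have $S_0\le0$ and $S_{l+1}-S_l\le\alpha'm$, and (2) gives $S_N\ge(\alpha'-g-3\beta)T$. Call $l$ a \emph{record} for $x$ if $S_l\ge\max(2\beta T,S_0,\dots,S_{l-1})$. Every $x\in\E$ has at least $(\alpha'-g-5\beta)T/(\alpha'm)\ge\theta N$ records.

Suppose that $l$ is a record for $x$, and that $y\in\E$ agrees with $x$ at all coordinates less than $lm$. For $k<l$ we have $\hat G_k(x)=\hat G_k(y)$, and hence $\|G_k(x)-G_k(y)\|\le\e e^{-\alpha m(l-k)}$. We expand
\begin{align*}
z_l(y)-z_l(x)={}&G_{l-1}(y)\cdots G_0(y)\,(z(y)-z(x))\\
&+\sum_{k<l}G_{l-1}(y)\cdots G_{k+1}(y)\,(G_k(y)-G_k(x))\,z_k(x).
\end{align*}
Using (1), and evaluating $S$ at $x$, we obtain
\begin{equation}\label{predict}
\frac{|z_l(y)-z_l(x)|}{|z_l(x)|}\le e^{\beta T-S_l}+\e\sum_{k<l}e^{-a_k}e^{S_k-S_l}e^{-(\alpha-\alpha')m(l-k)}\le\frac\tau2,
\end{equation}
provided that $T$ is large and $\e$ is small.

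Now fix the coordinates $(x_n)_{n<0}$. By Fubini's theorem it is enough to bound the conditional measure of $\E$. For each $l<N$ and each word $x_0\dots x_{lm-1}$ we define a unit vector $\zeta_l$. If some $x\in\E$ beginning with this word has $l$ as a record, choose one such point and put $\zeta_l=\bar z_l(x)$. Otherwise choose $\zeta_l$ arbitrarily. By \eqref{predict}, whenever $l$ is a record for a point $y\in\E$ we have $|\bar z_l(y)-\zeta_l|\le\tau$.

Let $X_l$ be the event that $(\hat G_l,\zeta_l)$ fails \eqref{kick}. It depends only on the first $l+1$ blocks of length $m$, and its probability given the first $l$ blocks is at most $4^{-2/\theta}$.

\emph{Predictable times force unlikely events.} The numbers $b_l=a_l-\log|G_l^*\bar\eta_{l+1}|$ are nonnegative, and by (3) their sum is at most $3\beta T$. So $b_l>gm/8$ for at most $24\beta N/g\le\theta N/4$ values of $l$. Hence, for large $N$, each $x\in\E$ has at least $\theta N/2$ records $l<N$ with $|G_l^*\bar\eta_{l+1}|\ge\sigma\|\hat G_l\|$.

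We have $|\eta_{l+1}|\ge e^{-\Gamma T}$, and $|z_l|\ge e^{-3\Gamma T}$ by (2). Therefore (4) gives
\[
|\ip{\bar\eta_{l+1}}{G_l\bar z_l}|=\frac{|\ip\eta z|}{|\eta_{l+1}|\,|z_l|}\le e^{-\Gamma T}<\tau.
\]
Comparing with \eqref{transverse}, we see that $X_l$ occurs at each of these records. The probability that at least $\theta N/2$ of the events $X_l$ occur is at most $2^N(4^{-2/\theta})^{\theta N/2}=2^{-N}$.
\end{proof}

\subsection{Joining two regular intervals}

\begin{prop}\label{wegner}
There are $\delta>0$, integers $w_0$ and $C_1$, and a neighborhood of $A$ such that the following holds for $B$ in this neighborhood, $r<s<t$ and $w\ge w_0$. The set of $x$ for which $[r,s]$ and $[s,t]$ are both $(\delta,w)$-regular and
\[
\max_kD_k(r,s,t)>C_1w
\]
has measure at most $C(t-r)e^{-cw}$.
\end{prop}

\begin{proof}
We may take $s=0$. Let $\beta$ and $m$ be given by Lemma \ref{escape}. The number $\delta$ is taken small enough for the finitely many requirements below, and $w_0$ is then taken large. The constants in expressions of the form $e^{\pm C\delta T}$ do not depend on $\delta$.

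Fix an integer $R>6\Gamma/\delta$ and consider the scales
\[
T_l=m\lceil2w/\delta\rceil R^l,\qquad0\le l\le d^2.
\]
Choose $C_1$ so that $C_1w\ge2\Gamma T_{d^2}$. By Proposition \ref{stable}, after discarding a set of measure $C(t-r)e^{-cw}$ we may assume that $D_i(r,0,t)\le w$ for every $i$ such that $A$ is $i$-stable.

Let $x$ be a remaining point of the set in question, with $D_k(r,0,t)>C_1w$. Note that $k<d$, since $D_d=0$. By \eqref{trivial}, both $|r|$ and $t$ are at least $T_{d^2}$. By Lemma \ref{regular}(1), all the ratios $\sigma_{i+1}/\sigma_i$ of $B_{r,0}$ and $B_{0,t}$ are at most $e^{-2w}$.

Let $U_i$ be the span of the first $i$ left singular vectors of $B_{r,0}$, and let $P$ be the orthogonal projection onto $U_k$. Let $e_1,\dots,e_d$ be the right singular vectors of $B_{0,t}$, and let $\pi_i$ be the orthogonal projection onto the span of $e_1,\dots,e_i$. By \eqref{angle},
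\begin{equation}\label{det}
|\det(\pi_i|_{U_i})|\le e^{-D_i(r,0,t)}\le|\det(\pi_i|_{U_i})|+2e^{-2w}.
\end{equation}

\emph{Step 1: two adjacent indices.} The operators $\pi_1P,\dots,\pi_dP$ have $d^2$ singular values in all, and the $d^2+1$ intervals $[e^{-6\Gamma T_l},e^{-\delta T_l}]$ are disjoint. So for one of the scales $T=T_l$, each of these singular values is either \emph{large}, meaning greater than $e^{-\delta T}$, or less than $e^{-6\Gamma T}$. Note that $2w\le\delta T$.

Let $h_i$ be the number of large singular values of $\pi_iP$, with $h_0=0$. Then $h_d=k$, and $h_{i+1}-h_i\in\{0,1\}$ by interlacing. By \eqref{det} we have $|\det(\pi_k|_{U_k})|<e^{-2\Gamma T}$, so $h_k<k$. Hence, in the sequence of increments $h_{i+1}-h_i$, some $0$ is immediately followed by a $1$. In other words, there are $j$ and $h$ with
\[
h_{j-1}=h_j=h,\qquad h_{j+1}=h+1.
\]
In particular $h<\min(j,k)$.

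We claim that $g_j<\alpha$. Otherwise $A$ is $j$-stable, and \eqref{det} shows that all singular values of $\pi_j|_{U_j}$ are at least $e^{-w}-2e^{-2w}>e^{-\delta T}$. Since $U_j\cap U_k$ has dimension $\min(j,k)$, this would give $h_j\ge\min(j,k)$, a contradiction.

\emph{Step 2: the vector $z$.} Let $\pi'$ be the orthogonal projection onto the span of $e_1,\dots,e_{j-1},e_{j+1}$. We claim that
\begin{equation}\label{minors}
\|\wedge^{h+1}(\pi_jP)\|\le e^{-6\Gamma T},\qquad\|\wedge^{h+1}(\pi'P)\|\ge e^{-C\delta T}.
\end{equation}
The first inequality holds because $h_j=h$. For the second, let $V$ be the span of the first $h$ right singular vectors of $\pi_jP$. The vectors $Pe_1,\dots,Pe_j$ lie within $e^{-6\Gamma T}$ of $V$. Since $h_{j+1}=h+1$, the vector $Pe_{j+1}$ is at distance at least $\frac12e^{-\delta T}$ from $V$. Since $h_{j-1}=h$, some $h$ of the vectors $Pe_1,\dots,Pe_{j-1}$ have a wedge of norm at least $ce^{-h\delta T}$. The wedge of these with $Pe_{j+1}$ has norm at least $ce^{-(h+1)\delta T}-Ce^{-6\Gamma T}$, which proves the claim.

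Put $\eta=e_1\wedge\dots\wedge e_j$ and $\eta'=e_1\wedge\dots\wedge e_{j-1}\wedge e_{j+1}$. Let $\omega$ and $\omega'$ run over the standard bases of $\wedge^{h+1}\R^d$ and $\wedge^{j-h-1}\R^d$, and consider the vectors
\[
z=\bigl((\wedge^{h+1}P)\,\omega\bigr)\wedge\omega'\in\wedge^j\R^d,
\]
which have norm at most $1$. The sum of $\ip\eta z^2$ over all $(\omega,\omega')$ is the squared Hilbert--Schmidt norm of $\wedge^{h+1}(\pi_jP)$. Indeed, the sum over $\omega'$ is the same in every orthonormal basis, and can be computed in the basis formed from the $e_i$. The same identity holds for $\eta'$ and $\pi'$. By \eqref{minors} we can therefore choose $(\omega,\omega')$ so that
\begin{equation}\label{zz}
|\ip\eta z|\le e^{-5\Gamma T},\qquad|\ip{\eta'}z|\ge e^{-C\delta T}.
\end{equation}

Divide the points $x$ into boundedly many measurable sets $\E$ according to the data $(k,T,j,h,\omega,\omega')$. It remains to check the hypotheses of Lemma \ref{escape} on each $\E$, since that lemma then gives $\mu(\E)\le e^{-cT}\le e^{-cw}$. Hypothesis (4) is the first inequality in \eqref{zz}.

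\emph{Step 3: the other hypotheses.} Let $x,y\in\E$ agree at all coordinates less than $n$, where $n\ge0$. A telescoping sum gives
\[
\|\wedge^kB_{r,0}(x)-\wedge^kB_{r,0}(y)\|\le C\sum_{r\le l<0}\|\wedge^kB_{l+1,0}(x)\|\,e^{-\alpha(n-l)}\,\|\wedge^kB_{r,l}(y)\|.
\]
By Lemma \ref{regular}(3), the last factor is at most $e^{Cw}\|\wedge^kB_{r,0}(y)\|/\|\wedge^kB_{l,0}(y)\|$. By regularity at both points, the sum is then at most
\[
e^{Cw}\|\wedge^kB_{r,0}(y)\|\sum_{l<0}e^{2\delta|l|-\alpha(n-l)}\le e^{Cw-\alpha n}\|\wedge^kB_{r,0}(y)\|.
\]
When $\kappa(G)\le\frac12$, the angle between the lines of $u(G)$ and $u(G')$ is at most $C\|G-G'\|/\|G\|$. Hence $\|P(x)-P(y)\|\le e^{Cw-\alpha n}$. As $z$ is a Lipschitz function of $P$ on $\E$, we get $|z(x)-z(y)|\le e^{C\delta T-\alpha n}$. This is (1) once $C\delta\le\beta$.

By Lemma \ref{regular}(2), the right singular vectors of $B_{0,T}$ agree with $e_1,\dots,e_d$ up to sign and up to an error $Ce^{4w-\gamma T}$. For small $\delta$, the second inequality in \eqref{zz} therefore remains true when $\eta'$ is formed from the singular vectors of $B_{0,T}$. The corresponding singular value of $\wedge^jB_{0,T}$ is $\sigma_1\cdots\sigma_{j-1}\sigma_{j+1}$. So
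\[
\log|\wedge^jB_{0,T}\,z|\ge(\phi_{j-1}+\phi_{j+1}-\phi_j)(0,T)-C\delta T\ge(\La_j-g_j-C\delta)T,
\]
which gives (2).

Finally, $\eta=\pm v(\wedge^jB_{0,t})$. Hence, by Lemma \ref{regular}(3),
\[
\log|(\wedge^jB_{0,T}^*)^{-1}\eta|\le\phi_j(T,t)-\phi_j(0,t)=D_j(0,T,t)-\phi_j(0,T)\le-(\La_j-C\delta)T,
\]
which gives (3).
\end{proof}

\subsection{Induction on scales}

Fix $\delta$, $w_0$ and $C_1$ as in Proposition \ref{wegner}. For $B$ near $A$, let $\rho(\ell,\delta_1,w)$ be the probability that $[0,\ell]$ is not $(\delta_1,w)$-regular.

\begin{lem}\label{scale}
There is an integer $C_2$ with the following property. If $\ell$ is even, $w_0\le w\le\ell$ is an integer, $\delta_1\ge 0$ and $\delta_2:=\delta_1+C_2w/\ell\le\delta$, then
\[
\rho(\ell^2,\delta_2,C_2\ell)\le C_2\bigl(\ell\,\rho(\ell,\delta_1,w)\bigr)^3+C_2\ell^8e^{-cw}.
\]
\end{lem}

\begin{proof}
Cover $[0,\ell^2]$ by the \emph{blocks} $[l\ell/2,\,l\ell/2+\ell]$ with $0\le l\le2\ell-2$. Call a block \emph{bad} for $x$ if it fails to be $(\delta_1,w)$-regular at every point that agrees with $x$ within distance $K\ell$ of the block. This has probability at most $\rho(\ell,\delta_1,w)$, and the events are independent for blocks more than $2K\ell$ apart. By locality, a block that is not bad is $(\delta_1,w+1)$-regular at $x$.

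We discard two sets. The first consists of the points having three bad blocks that are pairwise more than $2K\ell$ apart, and has measure at most $(2\ell\rho(\ell,\delta_1,w))^3$. The second is the union of the sets in Proposition \ref{wegner}, over all triples $r<s<t$ in $[0,\ell^2]$ and all integer tolerances $w'\ge w$. It has measure at most $C\ell^8e^{-cw}$.

For any remaining point, the bad blocks are covered by two intervals of length $(4K+3)\ell$. So $[0,\ell^2]$ splits into at most five consecutive intervals, each of which either has length at most $(4K+3)\ell$ or overlaps no bad block. Those of the first kind are $(0,C\ell)$-regular.

We claim that an interval $I$ of the second kind is $(\delta_2,w+1)$-regular. We prove the required inequality for $[r,t]\subset I$ by induction on $t-r$. If $t-r\le\ell/2$, then $[r,t]$ lies in a block that is not bad. Otherwise put $s=t-\ell/2$. The interval $[r,s]$ is $(\delta_2,w+1)$-regular by induction, and $[s,t]$ is $(\delta_1,w+1)$-regular. So $D_k(r,s,t)\le C_1(w+1)$, and
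\[
|\phi_k(r,t)-(t-r)\La_k|\le\delta_2(s-r)+\delta_1\frac\ell2+(C_1+2)(w+1).
\]
This is at most $\delta_2(t-r)+w+1$ if $C_2\ge4(C_1+1)$, proving the claim.

Finally, since the second set was discarded, the union of two adjacent $(\delta_2,w')$-regular intervals with $w'\ge w$ is $(\delta_2,(C_1+2)w')$-regular. Applying this at most four times shows that $[0,\ell^2]$ is $(\delta_2,C_2\ell)$-regular, for $C_2$ large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
Put $\delta(n)=\delta-n^{-1/4}$ and $w(n)=\lceil2C_2\sqrt n\rceil$. We claim that there are an integer $n_0$ and a neighborhood of $A$ on which
\begin{equation}\label{final}
\rho(n,\delta(n),w(n))\le n^{-4}\qquad\text{for all }n\ge n_0.
\end{equation}

For the cocycle $A$ itself, subintervals of length at most $c\sqrt n$ satisfy the regularity inequality automatically, and \eqref{ldt} applies to the longer ones. So $[0,n]$ is $(\delta/2,w(n)-1)$-regular for $A$ outside a set of measure $Cn^2e^{-c\sqrt n}$. Take $n_0$ large, and then take the neighborhood so small that on intervals of length at most $n_0^2$ the functions $\phi_k$ of $A$ and $B$ differ by at most $1$. Then \eqref{final} holds for $n_0\le n\le n_0^2$.

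For $n>n_0^2$ we argue by induction. Let $\ell$ be the least even integer with $\ell^2\ge n$. Since $n_0$ is large, we have $n_0\le\ell<n$, $C_2\ell\le w(n)$ and $\delta(\ell)+C_2w(\ell)/\ell\le\delta(n)$. Lemma \ref{scale} gives
\[
\rho(n,\delta(n),w(n))\le C_2\ell^{-9}+C_2\ell^8e^{-cw(\ell)}\le\ell^{-8}\le n^{-4}.
\]
This proves \eqref{final}.

By \eqref{final} and Lemma \ref{regular}(3), we have $D_k(0,n,2n)\le C\sqrt n$ outside a set of measure $n^{-4}$. On that set we use \eqref{trivial}. Thus $\int D_k(0,n,2n)\,d\mu\le C\sqrt n$ uniformly in the neighborhood, and Lemma \ref{criterion} shows that every partial sum of exponents is continuous there.
\end{proof}

\section{Generic cocycles}

The space $c^\alpha$ is an open subset of a Banach space, and the functions $\La_i$ are upper semicontinuous. So their common continuity points form a residual set. Together with Theorem \ref{above}, this proves the first statement of Theorem \ref{generic}.

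For the second statement we need one more lemma. Let $\mathcal T$ be the finite set consisting of the zero matrix and all $d\times d$ matrices with entries $\pm1$.

\begin{lem}\label{labels}
Let $B$ be a locally constant cocycle over $\mathcal A^\Z$, where $\mathcal A$ is finite. If $B$ is $i$-stable when regarded as a cocycle over $(\mathcal A\times\mathcal T)^\Z$, then $B$ is $i$-dominated.
\end{lem}

\begin{proof}
Let $T(x)\in\mathcal T$ be the second component of $x_0$, which we call its label. For some $\tau_0>0$, the cocycles $B(I+\tau T)$ with $0\le\tau\le\tau_0$ have $i$-gaps at all periodic points.

Fix $x\in\mathcal A^\Z$ and $n\ge1$, and write $B_s=B(f^sx)$. As in the proof of Proposition \ref{stable}, close up a long enough segment of $x$ by a long run of a fixed letter. Put arbitrary labels at the times $0,\dots,n$ and the label $0$ elsewhere. The sign of the dominant eigenvalue in $\wedge^i$ of the periodic product does not depend on $\tau$. Taking $\tau=0$, we see that it does not depend on the labels either. Letting the run grow, we obtain decomposable unit vectors $\xi,\eta$ such that
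\[
\Delta(T_0,\dots,T_n)=\bigl\langle\eta,\ \wedge^i\bigl((I+T_n)B_{n-1}(I+T_{n-1})\cdots B_0(I+T_0)\bigr)\xi\bigr\rangle
\]
does not take both signs on the vertices of the cube of matrices with entries at most $\tau_0$ in absolute value. The function $\Delta$ is affine in each entry, and it is not identically zero by \eqref{span}. Its value at an interior point of the cube is a convex combination, with positive weights, of its values at the vertices. So $\Delta$ has no zero in the interior.

Let $E$ and $F$ be the subspaces such that $\xi$ represents $E$ and $\eta$ represents $F^\perp$. Put $E_s=B_{0,s}E$ and $F_s=B_{s,n}^{-1}F$. We have shown that no small perturbation of the sequence carries a nonzero vector of $E$ into $F$, where the meaning of small does not depend on $x$ or $n$.

We finish with the usual argument of Ma\~n\'e and Bochi--Viana \cite{Ma,BoV}. The angles between $E_s$ and $F_s$ are uniformly bounded below, since otherwise a single small $T_s$ would give a zero of $\Delta$. Suppose that $s+m\le n$ and that unit vectors $e\in E_s$ and $e'\in F_s$ satisfy $|B_{s,s+m}e'|\ge\frac12|B_{s,s+m}e|$. Fix a small $\e>0$. At time $s$ send $e$ to $e+\e e'$. At each of the next $m-1$ times $l$, multiply $F_l$ by $1+\e$ and fix $E_l$. The image of $e$ at time $s+m$ then makes an angle at most $C\e^{-1}(1+\e)^{-m}$ with $F_{s+m}$. If $m$ is large, one more small perturbation moves it into $F_{s+m}$, which is impossible.

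Hence there is $m$, independent of $x$ and $n$, such that the norm of $B_{s,s+m}$ on $F_s$ is at most half its least expansion on $E_s$. It follows that $\sigma_{i+1}(B^n(x))\le C2^{-n/m}\sigma_i(B^n(x))$.
\end{proof}

Now let the alphabet be a Cantor set $X$. Consider the cocycles $A\in c^\alpha$ that are continuity points of all the $\La_i$ and do not lie on the boundary of the open set of $i$-dominated cocycles for any $i$. They form a residual set. Suppose that such an $A$ is not $i$-dominated and has $g_i(A)>\alpha$. Then $A$ has an open neighborhood $\U$ that contains no $i$-dominated cocycle, on which $g_i>\alpha$, and on which $\La_i$ varies by less than $\alpha/100$.

Take a locally constant $B\in\U$. It factors through $\mathcal A^\Z$ for some finite partition $\mathcal A$ of $X$ into clopen sets. Since $X$ has no isolated points, we can divide each element of $\mathcal A$ into nonempty clopen pieces labelled by $\mathcal T$. The resulting factor map $X^\Z\to(\mathcal A\times\mathcal T)^\Z$ is Lipschitz and sends the product measure to a fully supported Bernoulli measure. Pulling back by this map is continuous in the H\"older norm and preserves Lyapunov exponents.

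By Lemma \ref{labels}, $B$ is not $i$-stable over $(\mathcal A\times\mathcal T)^\Z$. Proposition \ref{drop} then produces two cocycles whose pullbacks lie in $\U$ and whose values of $\La_i$ differ by more than $\alpha/100$. This contradiction completes the proof of Theorem \ref{generic}.

\end{document}
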